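\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Dynamical stability of the Bryant soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Bryant soliton is dynamically stable under Ricci flow in every dimension $n\ge3$. No symmetry, sign of curvature, or decay is required of the perturbation, and the power weight imposed on its derivative is optimal. The proof adapts a method of Stolarski and Waldron: we estimate the velocity of the flow directly, and use an almost-orthogonality identity to control the drift along the family of rescaled solitons.
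\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complete Riemannian metric $g$ is a \emph{steady gradient Ricci soliton} if
$$\Ric(g)=\nabla^2f$$
for some function $f$. These metrics are fixed points, modulo diffeomorphisms, of the Ricci flow $\p_tg=-2\Ric(g)$. The basic example in dimension $n\ge3$ is the rotationally symmetric soliton $(\R^n,\bar g,f)$ of Bryant \cite{Bry05}. It models the degenerate neckpinch \cite{AIK15}. By work of Brendle \cite{Bre13,Bre20}, it is the only noncompact singularity model in dimension three besides the cylinder and its quotient, and Brendle-Naff \cite{BN23} proved a corresponding result in higher dimensions under curvature hypotheses. The stability problem asks whether a flow that starts near $\bar g$ exists for all time and returns to the soliton.

For Ricci-flat metrics there is a well-developed theory. \v{S}e\v{s}um \cite{Ses06} deduced dynamical stability from linear stability and integrability on closed manifolds, and Deruelle-Kr\"oncke \cite{DK21} and Kr\"oncke-Petersen \cite{KP20} treated ALE spaces. Stolarski-Waldron \cite{SW26} recently found a different route to these theorems. They observe that the velocity of the flow solves the linearized equation exactly, and that integrability makes its component along the kernel quadratically small. A barrier and a Liouville theorem then control the velocity, with no need for moving reference metrics.

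For steady solitons, most results concern flows that reduce to a scalar equation. These include the work of Wu \cite{Wu93} on surfaces and of Chau-Schn\"urer \cite{CS05} in the K\"ahler setting; see also \cite{CSS07} for the bowl soliton of mean curvature flow, and \cite{LT26} for linear stability of K\"ahler solitons. The closest result for the full Ricci flow system is due to Deruelle \cite{Der15}. He gave criteria for linear stability of steady solitons, and deduced dynamical stability under perturbations that are small in $L^\infty\cap L^2(e^f\,dV)$. On the Bryant soliton $f$ grows linearly, so this requires exponential decay. To our knowledge, stability of the Bryant soliton was not known for any polynomial rate of decay, in any dimension.

The difficulty lies at infinity. At distance $r$ from the tip, the soliton resembles a shrinking cylinder of radius comparable to $\sqrt r$. A relative change in this radius is amplified by a factor of order $r$ before the region is absorbed by the tip. One therefore cannot expect a slowly decaying perturbation to stay small in a fixed gauge. We show that the geometry nevertheless stays close to that of the soliton, even if the perturbation does not decay at all.

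Normalize the soliton so that $\bar R+|\bar\nabla f|^2=1$ and $f(o)=1$, where $o$ is the tip. Then $f$ is comparable to $1+\operatorname{dist}(o,\cdot)$. For a symmetric 2-tensor $h$ and $\ell\ge0$, put
\begin{equation}\label{norm}
|h|_*=|h|+\sum_{j=1}^8f^{\frac{j+1}2}|\bar\nabla^jh|,\qquad \|h\|_\ell=\sup_{\R^n}f^\ell|h|_* .
\end{equation}
Thus $\bar\nabla h$ carries the weight $f$, and further derivatives are measured at the curvature scale $f^{1/2}$. Write $R_{\max}(t)=\sup R(\cdot,t)$.

\begin{thm}\label{thm:main}
For each $n\ge3$ there exist $\eps_0,C>0$ as follows. Let $h$ be smooth with $\eps:=\|h\|_0\le\eps_0$. Then the complete, bounded-curvature Ricci flow with $g(0)=\bar g+h$ exists for all $t\ge0$ and has the following properties.
\begin{enumerate}
\item For all $t$ we have $|\Rm|\le C$ and $|R_{\max}(t)-1|\le C\eps$. At every point, $g(t)$ is $\delta(\eps)$-modelled on $\bar g$ (Definition \ref{defn:model}), where $\delta(\eps)\to0$ as $\eps\to0$.
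\item There are points $x_t$ such that
$$\big(\R^n,R_{\max}(t)\,g(t),x_t\big)\longrightarrow(\R^n,\bar g,o)\qquad(t\to\infty)$$
in the smooth pointed Cheeger-Gromov sense.
\item If $|h|_*\to0$ at infinity, then $R_{\max}(t)\to1$, so that $(\R^n,g(t),x_t)$ converges to the original soliton. If $\|h\|_\ell<\infty$ for some $\ell>0$, then
$$|R_{\max}(t)-1|\le C_{n,\ell}\,\|h\|_\ell\,(1+t)^{-\ell}.$$
\end{enumerate}
\end{thm}

\begin{rmk}
We comment on the class of perturbations.
\begin{itemize}
\item It contains every $h$ for which $f^j|\bar\nabla^jh|$ is small for $0\le j\le8$. This is a weighted condition of the kind used in the ALE theory, with decay rate zero.
\item The radial sectional curvatures of $\bar g$ are $O(f^{-2})$, while $h$ may change them by $\eps f^{-3/2}$. Hence $g(0)$ may have negative Ricci eigenvalues arbitrarily far out.
\item The number of derivatives in \eqref{norm} has not been optimized.
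\end{itemize}
\end{rmk}

Our second result shows that the rescaling in (2) is necessary, and that the weight in \eqref{norm} cannot be replaced by a lower power.

\begin{thm}\label{thm:sharp}
Let $n\ge3$ and $0<\eps\le\eps_0$.
\begin{enumerate}
\item There exists $h$ with $\|h\|_0\le\eps$ for which $R_{\max}(t)$ has no limit as $t\to\infty$.
\item For each $\alpha<1$ there exists a smooth, compactly supported $h$ with
$$|h|+\sum_{j=1}^8f^{\alpha+\frac{j-1}2}|\bar\nabla^jh|\le\eps$$
such that the Ricci flow from $\bar g+h$ becomes singular in finite time.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{thm:main} takes its plan from \cite{SW26}. We evolve $f$ by the heat equation to obtain a function $F$, and study $\calM=\Ric-\nabla^2F$. Up to a constant factor, this is the velocity of the flow modulo diffeomorphisms, and it solves the linearized equation. The soliton has an integrable deformation given by scaling, along which Hamilton's constant $R+|\nabla f|^2$ is a coordinate. This constant extends to a function $Q$ along any flow, and
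$$(\p_t-\Delta)Q=-2|\calM|^2 .$$
So the velocity drives the scale only at second order. This identity replaces the quantitative almost-orthogonality theorem of \cite{SW26}. We never estimate the difference between $g(t)$ and a reference solution.

The barriers of \cite{SW26} need faster than quadratic curvature decay, which fails here. We instead compare $|\calM|$ with the scalar curvature. This comparison is due to Anderson-Chow \cite{AC05} in dimension three, and Bamler-Kleiner \cite{BK22} combined it with a vanishing theorem for ancient solutions in their work on uniqueness through singularities. In higher dimensions the comparison has an error term, which we bound using the smallness of $\calM$ itself. The device of generating solutions of the linearized equation from a vector field evolved by a heat equation is used by Brendle \cite{Bre20}. We also rely on the classification theorems of \cite{Bre13,BN23}, which are applied only to limits.

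Section \ref{sec:velocity} derives the evolution equations. Section \ref{sec:prelim} reviews the soliton and proves that it is rigid among nearby steady solitons. Section \ref{sec:controlled} describes flows with small velocity, and Section \ref{sec:parabolic} contains the comparison principle and the Liouville theorem. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Sections \ref{sec:stability} and \ref{sec:sharp}. Constants $c,C>0$ depend only on $n$, unless a subscript indicates further dependence.

\section{The velocity and almost-orthogonality}\label{sec:velocity}

\subsection{Evolution equations}

Our convention is that $R_{ijij}$ is a sectional curvature. The curvature acts on symmetric 2-tensors by $(\Ro N)_{ij}=R_{ikjl}N^{kl}$, so that $\Ro g=\Ric$. Along a Ricci flow we write
$$\Box=\p_t-\Delta,\qquad \Delta_LN=\Delta N+2\Ro N-\Ric\circ N-N\circ\Ric .$$
Given a solution of $\Box F=0$, define
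\begin{equation}\label{MQ}
\calM=\Ric-\nabla^2F,\qquad Q=|\nabla F|^2+2\Delta F-R=|\nabla F|^2+R-2\tr\calM .
\end{equation}
After pulling back by the flow of $\nabla F$, the time derivative of the metric becomes $-2\calM$.

\begin{lemma}[Almost-orthogonality]\label{lemma:evolution}
We have
\begin{equation}\label{evolution}
\p_t\calM=\Delta_L\calM,\qquad \Box Q=-2|\calM|^2 .
\end{equation}
Moreover, at each time,
\begin{gather}
|\Rm(\cdot,\cdot,\cdot,\nabla F)|\le2|\nabla\Ric|+2|\nabla\calM|,\label{RmF}\\
\langle\nabla R,\nabla F\rangle+\Delta R+2|\Ric|^2=2\langle\Ric,\calM\rangle+2\Delta\tr\calM-2\Div\Div\calM .\label{dRdF}
\end{gather}
\end{lemma}

\begin{proof}
Both $\Ric$ and the Hessian of a solution of the heat equation solve $\p_tN=\Delta_LN$; see \cite[Chapter 2]{CLN06}. The equation for $Q$, a forward variant of Perelman's pointwise identity \cite[\S9]{Per02}, follows from
$$\Box|\nabla F|^2=-2|\nabla^2F|^2,\qquad\Box\Delta F=2\langle\Ric,\nabla^2F\rangle,\qquad\Box R=2|\Ric|^2 .$$
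Antisymmetrizing $\nabla\nabla^2F=\nabla\Ric-\nabla\calM$ gives \eqref{RmF}. Finally, $\Div\nabla^2F=\nabla\Delta F+\Ric(\nabla F)$ and the Bianchi identity give
$$\Ric(\nabla F)=-\tfrac12\nabla R+\nabla\tr\calM-\Div\calM .$$
The divergence of this equation is \eqref{dRdF}.
\end{proof}

\subsection{Comparison with the scalar curvature}

For a curvature tensor with $R>0$, let $\Lambda$ be the largest eigenvalue of $\Ro$ and put
$$D=\Lambda-\frac{|\Ric|^2}{R}.$$
Along a Ricci flow with $R>0$, define
$$\calH=\Box-2\langle\nabla\log R,\nabla\,\cdot\,\rangle .$$

\begin{lemma}[cf.\ \cite{AC05}]\label{lemma:AC}
If $\p_tN=\Delta_LN$, then $u=|N|/R$ satisfies $\calH u\le2Du$ wherever $N\ne0$.
\end{lemma}

\begin{proof}
We have $\Box|N|^2=-2|\nabla N|^2+4\langle\Ro N,N\rangle$, so Kato's inequality gives $\Box|N|\le2\Lambda|N|$. Now use $\calH u=R^{-1}(\Box|N|-u\,\Box R)$.
\end{proof}

Anderson and Chow showed that $D\le0$ when $n=3$. In general we use the following criterion.

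\begin{lemma}\label{lemma:algebra}
Let $\Rm$ be an algebraic curvature tensor with $R>0$, and let $e$ be a unit vector. Then $D\le0$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\Rm$ is invariant under the orthogonal group of $e^\perp$ and has nonnegative sectional curvature.
\item[(b)] $\Rm(\cdot,\cdot,\cdot,e)=0$, and the restriction of $\Rm/R$ to $e^\perp$ is sufficiently close to a tensor of constant curvature.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Ro$ has at most one positive eigenvalue, counted with multiplicity. Expand $g=\sum c_iN_i$ in an orthonormal eigenbasis, with $\Ro N_1=\Lambda N_1$. Then $0<R=\langle\Ro g,g\rangle\le\Lambda c_1^2$, and hence
$$|\Ric|^2=|\Ro g|^2\ge\Lambda^2c_1^2\ge\Lambda R .$$
It remains to count the positive eigenvalues.

In case (a), let $K$ and $L$ be the sectional curvatures of planes containing and orthogonal to $e$, respectively. Then $\Ro$ acts by $-L$ on trace-free tensors on $e^\perp$, and by $-K$ on symmetric products of $e$ with vectors in $e^\perp$. The orthogonal complement of these spaces is two-dimensional and contains $e\otimes e$. Since $\langle\Ro(e\otimes e),e\otimes e\rangle=0$, it carries at most one positive eigenvalue.

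In case (b), $\Ro$ vanishes on symmetric products of $e$ with any vector. For constant curvature one on $e^\perp$, the operator on $\mathrm{Sym}^2(e^\perp)$ has the simple eigenvalue $n-2$, and all its other eigenvalues equal $-1$. These signs persist under a small perturbation.
\end{proof}

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{The Bryant soliton}

We use the following standard facts; see \cite{Bry05} and \cite[Chapter 1]{Chow07}. The metric $\bar g=ds^2+\bar\psi(s)^2g_{S^{n-1}}$ has positive curvature operator. As $s\to\infty$,
\begin{equation}\label{asymptotics}
f/s\to1,\qquad f\bar R\to\tfrac{n-1}2,\qquad\bar\psi^2/f\to2(n-2).
\end{equation}
As $x\to\infty$, the pointed manifolds $(\R^n,\bar R(x)\bar g,x)$ converge smoothly to the round cylinder $S^{n-1}\times\R$ of scalar curvature one. Consequently
\begin{equation}\label{bryantbounds}
|\bar\nabla^k\overline{\Rm}|\le C_kf^{-1-k/2},\qquad|\bar\nabla\bar R|\le C\bar R^2,
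\end{equation}
where the second bound follows from \eqref{dRdF} with $\calM=0$.

\begin{defn}\label{defn:model}
A metric $g$ is \emph{$\delta$-modelled on $\bar g$ at $x$} if there are a point $\bar x$ and an embedding $\Phi$ of $B_{\bar g}(\bar x,10n\bar r)$, where $\bar r=\bar R(\bar x)^{-1/2}$, such that $\Phi(\bar x)=x$ and
$$\bar r^{\,j}\,|\bar\nabla^j(\Phi^*g-\bar g)|\le\delta\qquad(0\le j\le4).$$
\end{defn}

For small $\delta$ this implies that $R(x)>0$ and, in suitable orthonormal frames,
\begin{equation}\label{jets}
\sum_{k=0}^2R(x)^{-1-k/2}\,\big|\nabla^k\Rm(x)-\bar\nabla^k\overline{\Rm}(\bar x)\big|\le C\delta,\qquad\inj(x)\ge cR(x)^{-1/2}.
\end{equation}
We will use \eqref{jets} in two ways. If $\delta$ and $R(x)$ are small, then $\bar x$ is far from the tip, so the normalized curvature and its first two derivatives at $x$ are close to those of the cylinder. If $R(x)\ge\eta$ and $\delta$ is small depending on $\eta$, then the curvature operator at $x$ is bounded below by some $c_\eta>0$.

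\subsection{Ancient solutions}

We quote two classification results. Recall that a metric is \emph{$\kappa$-noncollapsed} if every ball of radius $r$ on which $|\Rm|\le r^{-2}$ has volume at least $\kappa r^n$. It is \emph{uniformly PIC} if $R>0$ and its isotropic curvatures are bounded below by a fixed positive multiple of $R$.

\begin{thm}[\cite{Bre13,BN23}]\label{thm:classification}
Let $(X^n,g)$ be a complete, noncompact, $\kappa$-noncollapsed steady gradient soliton with bounded, positive curvature operator. If $n\ge4$, assume also that it is uniformly PIC. Then it is the Bryant soliton, up to scale.
\end{thm}

For $n=3$ this is contained in \cite{Bre13}. For $n\ge4$ it is a special case of \cite{BN23}, which shows that a complete, noncompact, $\kappa$-noncollapsed ancient flow with bounded curvature that is uniformly PIC and weakly PIC2 is a shrinking cylinder, a quotient of one, or the Bryant soliton.

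\begin{thm}[\cite{BHS11,DHS12}]\label{thm:round}
Let $g(t)$, $t\le0$, be an ancient Ricci flow on a closed manifold of dimension $d$, with $0<R\le C(1+|t|)^{-1}$. If $d\ge3$, assume that $\Rm/R$ is everywhere sufficiently close to a tensor of constant curvature. Then $g(t)$ has constant sectional curvature.
\end{thm}

\subsection{Rigidity among nearby solitons}

Condition \eqref{jets} does not by itself give a sign to the radial curvatures. On a soliton, however, the sign can be recovered.

\begin{lemma}\label{lemma:rigidity}
Let $(X^n,g)$ be complete, with $R>0$, $\Ric=\nabla^2F$, and $R+|\nabla F|^2=q\in[\frac12,2]$. Suppose that \eqref{jets} holds at every point, with $\delta$ sufficiently small depending on $n$. Then $(X,qg)$ is isometric to $(\R^n,\bar g)$, and $F$ corresponds to $f$ plus a constant.
\end{lemma}

\begin{proof}
We first show that the curvature operator is positive. By the comments after \eqref{jets}, it suffices to consider points where $R\le\eta$, for a small dimensional constant $\eta$. Let $\omega$ denote quantities that tend to zero with $\eta$ and $\delta$.

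At such a point $\frac14\le|\nabla F|^2\le2$. Put $e=\nabla F/|\nabla F|$. By \eqref{RmF} and \eqref{jets},
\begin{equation}\label{mixed}
|\Rm(\cdot,\cdot,\cdot,e)|\le\omega R^{3/2}.
\end{equation}
In particular, $e$ is close to the axis of the approximating cylinder, and $\Rm\ge cR$ on $\Lambda^2e^\perp$.

The flow generated by the soliton has $\p_tg=-\mathcal L_{\nabla F}g$, so $\Delta_L\Ric=-\mathcal L_{\nabla F}\Ric$. Equivalently, $\nabla_{\nabla F}\Ric=-\Delta\Ric-2\Ro\,\Ric$. Inserting this into the general identity
$$\nabla_{\nabla F}\nabla^2F+(\nabla^2F)^2+\Rm(\cdot,\nabla F,\cdot,\nabla F)=\tfrac12\nabla^2|\nabla F|^2$$
gives the formula underlying Hamilton's Harnack inequality \cite{Ham93}:
$$\Rm(\cdot,\nabla F,\cdot,\nabla F)=\Delta\Ric-\tfrac12\nabla^2R+2\Ro\,\Ric-\Ric^2 .$$
On the cylinder, the right side is $R^2/(n-1)^2$ times the metric of the spherical factor. Hence \eqref{jets} gives $\Rm(v,e,v,e)\ge cR^2|v|^2$ for $v\perp e$. For a nonzero 2-vector $\phi=e\wedge v+\sigma$ with $\sigma\in\Lambda^2e^\perp$, we conclude from \eqref{mixed} that
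$$\Rm(\phi,\phi)\ge cR^2|v|^2-\omega R^{3/2}|v||\sigma|+cR|\sigma|^2>0 .$$

The remaining hypotheses of Theorem \ref{thm:classification} are easily checked. Since $\Delta F=R>0$, the manifold is noncompact. By \eqref{jets}, it has bounded curvature and is $\kappa$-noncollapsed. For $n\ge4$, the tensors $\overline{\Rm}/\bar R$ together with that of the cylinder form a compact set of tensors with positive isotropic curvature, so $g$ is uniformly PIC.

Thus $g$ is a multiple of $\bar g$. The function $F-f$ has parallel gradient, so it is constant by positivity of the curvature. The value of $q$ then determines the scale.
\end{proof}

\section{Flows with small velocity}\label{sec:controlled}

\subsection{Well-posedness}

Let $g(0)=\bar g+h$ with $\|h\|_0$ small. By \cite{Shi89,CZ06}, there is a unique complete Ricci flow $g(t)$ with curvature bounded on compact subintervals of a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$, the curvature is unbounded as $t\to T_{\max}$. Let $F=f+v$, where $v$ is the solution of $\Box v=\Delta f$, $v(0)=0$, that is bounded on compact time intervals. Then
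$$\Box F=0,\qquad F(0)=f,$$
and we define $\calM$ and $Q$ by \eqref{MQ}.

When $h=0$ we have $\calM=0$ and $Q=1$. In general, $\nabla^2f-\bar\nabla^2f$ is a contraction of $g^{-1}$, $\bar\nabla h$, and $df$. So \eqref{norm} and \eqref{bryantbounds} give, at $t=0$,
\begin{equation}\label{initial}
\begin{gathered}
R\ge cf^{-1},\qquad|\nabla^k\Rm|\le Cf^{-1-k/2}\quad(k\le6),\\
|Q-1|\le C|h|_*,\qquad|\nabla^k\calM|\le C|h|_*f^{-1-k/2}\quad(k\le2).
\end{gathered}
\end{equation}
The bound on $\calM$ is the reason for the weight in \eqref{norm}.

\begin{lemma}\label{lemma:shorttime}
On $[0,T_{\max})$ we have $F\ge1$ and $R\ge c/F$. For each $T<T_{\max}$ there is a constant $C_T$, depending on the solution, such that on $[0,T]$
$$|F-f|+|\nabla F|+\sum_{k=0}^6f^{1+k/2}|\nabla^k\Rm|+\sum_{k=0}^2f^{1+k/2}|\nabla^k\calM|\le C_T .$$
\end{lemma}

\begin{proof}
The first claims follow from the maximum principle, since $\Box R\ge0$ and $\Box F^{-1}=-2F^{-3}|\nabla F|^2\le0$.

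Without the weights, the remaining bounds follow from Shi's estimates with initial derivative bounds \cite[Theorem 3.29]{MT07} and linear parabolic estimates for $v$. For $N=\Rm$ or $N=\calM$ we have
$$\Box|\nabla^kN|\le C\sum_{i=0}^k|\nabla^i\Rm|\,|\nabla^{k-i}N|$$
wherever $\nabla^kN\neq0$. Also $\Box f^{-1-k/2}\ge-C_Tf^{-1-k/2}$. The weighted bounds follow by induction on $k$, by comparison with multiples of $e^{C_Tt}f^{-1-k/2}$.
\end{proof}

\subsection{The shape of a time slice}

\begin{defn}\label{defn:controlled}
The flow is \emph{$\delta$-controlled} on $[0,T]$ if $\|h\|_0\le\delta$ and, at every point of $\R^n\times[0,T]$, the metric is $\delta$-modelled on $\bar g$ and
$$|\calM|\le\delta R,\qquad|Q-1|\le\delta .$$
\end{defn}

From now on $\delta_0$ is a small dimensional constant, which will be decreased finitely many times.

\begin{lemma}\label{lemma:structure}
Suppose that the flow is $\delta$-controlled on $[0,T]$, with $\delta\le\delta_0$. Then the following hold on $[0,T]$.
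\begin{enumerate}
\item[(a)] We have $0<R\le2$, $\big||\nabla F|^2+R-1\big|\le C\delta$, and
$$|\nabla^k\Rm|\le CR^{1+k/2}\quad(k\le6),\qquad|\nabla^k\calM|\le C\delta R^{1+k/2}\quad(k\le2).$$
\item[(b)] We have $|\langle\nabla R,\nabla F\rangle|\le CR^2$ and $D\le C\delta^{1/2}R^{5/4}$.
\item[(c)] The function $F(\cdot,t)$ has a unique critical point $x_t$, which is its minimum, and its other nonempty level sets are spheres. With $m(t)=F(x_t,t)$, we have
\begin{equation}\label{RandF}
\tfrac12\le m'(t)\le2,\qquad\frac{c}{1+F-m}\le R\le\frac{C}{1+F-m}.
\end{equation}
All points with $R\ge\frac12$ lie within distance $C$ of $x_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first two claims follow from \eqref{jets} and \eqref{MQ}. By \eqref{jets} we also have $|\Rm|\le CR$, $|\nabla R|\le CR^{3/2}$, and $|\p_tR|\le CR^2$. Hence $R$ is comparable to $R(x,t)$ on the backward parabolic neighborhood of $(x,t)$ of radius $cR(x,t)^{-1/2}$, truncated at time zero. If this neighborhood reaches time zero, then \eqref{initial} gives scale-invariant initial bounds on it. The derivative bounds now follow from the local estimate \cite[Theorem 3.29]{MT07} and local estimates for the linear equation \eqref{evolution}.

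(b) By (a) and \eqref{dRdF},
\begin{equation}\label{radialR}
\big|\langle\nabla R,\nabla F\rangle+\Delta R+2|\Ric|^2\big|\le C\delta R^2,
\end{equation}
which gives the first claim.

The function $D$ is homogeneous of degree one and locally Lipschitz on curvature tensors with $R>0$. By Lemma \ref{lemma:algebra}(a) it is nonpositive on the soliton, so \eqref{jets} gives $D\le C\delta R$. We claim that also $D\le CR^{3/2}$. It suffices to check this where $R$ is below a small dimensional constant. There $|\nabla F|\ge\frac12$, and \eqref{RmF} gives $|\Rm(\cdot,\cdot,\cdot,e)|\le CR^{3/2}$ for $e=\nabla F/|\nabla F|$. Thus $e$ is close to the axis of the approximating cylinder. Let $\Rm'$ be the restriction of $\Rm$ to $e^\perp$, extended by zero. Then $|\Rm-\Rm'|\le CR^{3/2}$, and Lemma \ref{lemma:algebra}(b) applies to $\Rm'$. This proves the claim. The stated bound is the geometric mean of the two.

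(c) By \eqref{jets} and \eqref{radialR}, we can fix a dimensional constant $\eta\in(0,\frac18)$ such that
\begin{equation}\label{radialRsign}
\langle\nabla R,\nabla F\rangle\le-R^2/n\qquad\text{wherever }R\le2\eta .
\end{equation}
Let $\Omega=\{|\nabla F|^2\le1-\eta\}$. For small $\delta_0$ we have $R\le2\eta$ off $\Omega$ and $R\ge\eta/2$ on $\Omega$. Hence $\nabla^2F=\Ric-\calM\ge cg$ on $\Omega$, and every critical point is a nondegenerate minimum. Since $F$ is proper and bounded below on a connected manifold, Morse theory shows that there is exactly one critical point and that the regular level sets are spheres. The point $x_t$ depends differentiably on $t$, and
$$m'=\Delta F(x_t)=(R-\tr\calM)(x_t)=1+O(\delta).$$

Along a descending unit-speed gradient line in $\Omega$, the function $|\nabla F|$ decreases at rate at least $c$. The line therefore stays in $\Omega$ and reaches $x_t$ within length $C$. This proves the last claim, and also the bounds on $R$ in $\Omega$. Along gradient lines outside $\Omega$, (b) and \eqref{radialRsign} give
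$$\frac{d(R^{-1})}{dF}=-\frac{\langle\nabla R,\nabla F\rangle}{R^2|\nabla F|^2}\in[c,C].$$
Integrating from $\p\Omega$ completes the proof of \eqref{RandF}.
\end{proof}

\subsection{Regions of small curvature}

\begin{lemma}\label{lemma:neck}
Let $g_i(t)$ be flows starting from $\bar g+h_i$ that are $\delta_0$-controlled on $[0,t_i]$. Suppose that $R_i:=R_{g_i}(y_i,t_i)\to0$, and put $\tilde g_i(s)=R_i\,g_i(t_i+s/R_i)$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item[(a)] If $t_iR_i\to\infty$, then $(\R^n,\tilde g_i(s),y_i)$ converges smoothly, for $s\le0$, to a shrinking round cylinder $S^{n-1}\times\R$. The level sets of $F_i(\cdot,t_i)$ through $y_i$ converge to a cross-section.
\item[(b)] If $t_iR_i$ is bounded and $\|h_i\|_0\to0$, then $(\R^n,\tilde g_i(0),y_i)$ converges in $C^4$ to a round cylinder.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $A>0$. On the $g_i(t_i)$-ball of radius $AR_i^{-1/2}$ about $y_i$, the function $F_i$ varies by at most $CAR_i^{-1/2}=o(R_i^{-1})$. By \eqref{RandF}, $F_i-m_i$ is comparable to $R_i^{-1}$ there. Wherever $F_i-m_i$ is large, we have
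$$\p_t(F_i-m_i)=R-\tr\calM-m_i'\in[-3,-\tfrac14].$$
So for large $i$, at all points of this ball and all times $-t_iR_i\le s\le0$,
\begin{equation}\label{typeI}
c(1+|s|)^{-1}\le R_{\tilde g_i}\le C(1+|s|)^{-1}.
\end{equation}
These constants do not depend on $A$. By \eqref{jets}, Lemma \ref{lemma:structure}(a), and Hamilton's compactness theorem \cite{Ham95}, a subsequence converges to a complete flow with bounded curvature.

(a) The limit is ancient and the convergence is smooth. Put $z_i=R_i^{1/2}(F_i-F_i(y_i,t_i))$. With respect to $\tilde g_i$, on compact sets we have
$$\tfrac12\le|\nabla z_i|\le2,\qquad|\nabla^2z_i|+|\p_sz_i|\le CR_i^{1/2}.$$
Hence $z_i$ converges to a time-independent function whose gradient is nonzero and parallel. The limit therefore splits as $\Sigma\times\R$, where $\Sigma$ is an ancient flow satisfying \eqref{typeI}.

By \eqref{jets}, the normalized curvature tensor of $\Sigma$ is within $C\delta_0$ of constant curvature. Myers' theorem shows that $\Sigma$ is compact, and Theorem \ref{thm:round} shows that it has constant curvature. For large $i$, a component of $\{z_i=0\}$ is a small graph over $\Sigma\times\{0\}$. By Lemma \ref{lemma:structure}(c), this component is the whole level set and $\Sigma$ is a sphere.

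(b) The bounds on six derivatives of the curvature hold down to the initial time, so the convergence is in $C^4$, uniformly in time. By \eqref{typeI}, the initial scalar curvature at $y_i$ is comparable to $R_i$. Hence $y_i\to\infty$, and since $\|h_i\|_0\to0$, the initial slice of the limit is a round cylinder. By uniqueness \cite{CZ06}, so is the final slice.
\end{proof}

\section{Parabolic estimates}\label{sec:parabolic}

\subsection{Barriers}

Until \S\ref{ss:liouville}, the flow is $\delta_0$-controlled on $[0,T]$. We first construct a bounded supersolution that absorbs the error $D$ in Lemma \ref{lemma:AC}.

\begin{lemma}\label{lemma:barrier}
There are dimensional constants $c_0,C_0>0$ and a function $w=w(R)$, with $1\le w\le6$, as follows. For every smooth positive function $P=P(F,t)$,
\begin{equation}\label{barrier}
\min\{\calH(wP),\Box(wP)\}\ge w\Big(2c_0R^{5/4}P+P_t-C_0R|P_F|-C_0|P_{FF}|\Big).
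\end{equation}
The constants are unchanged if $\delta_0$ is decreased.
\end{lemma}

\begin{proof}
For a constant $A\ge1$, let
$$w(R)=1+\int_0^R\frac{d\rho}{\rho^{3/4}+A\rho^2}.$$
Since $R\le2$, we have $w\le1+4R^{1/4}\le6$. A calculation gives
$$\calH w=w'\left(2|\Ric|^2-\Big(\frac{w''}{w'}+\frac2R\Big)|\nabla R|^2\right)=w'\left(2|\Ric|^2-\frac{5|\nabla R|^2}{4R(1+AR^{5/4})}\right).$$
By \eqref{bryantbounds} and \eqref{jets}, $|\nabla R|^2\le C(R+\delta_0^2)R^3$. The last fraction is therefore at most $C(A^{-4/5}+\delta_0^2)R^2$. Fix $A$ large and take $\delta_0$ small, so that this is at most $R^2/n$. Since $|\Ric|^2\ge R^2/n$, we obtain
$$\Box w\ge\calH w\ge w'R^2/n\ge2c_0R^{5/4}w .$$

Next, $\Box P=P_t-P_{FF}|\nabla F|^2$. By Lemma \ref{lemma:structure}(b) and $w'\le R^{-3/4}$,
$$|\langle\nabla\log R,\nabla P\rangle|+|\langle\nabla w,\nabla P\rangle|\le CR|P_F| .$$
The product rule now gives \eqref{barrier}.
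\end{proof}

Using Lemma \ref{lemma:structure}(b), we decrease $\delta_0$ so that
\begin{equation}\label{deficit}
2D\le c_0R^{5/4}.
\end{equation}

\subsection{Comparison principle}

\begin{lemma}\label{lemma:comparison}
Let $\p_tN=\Delta_LN$ on $[t_0,t_1]\subset[0,T]$, with $|N|/R$ bounded. Let $G>0$ satisfy $\calH G\ge c_0R^{5/4}G$. If $|N|\le GR$ at time $t_0$, then $|N|\le GR$ on $[t_0,t_1]$.
\end{lemma}

\begin{proof}
The function $u=|N|/R-G$ is bounded above. Where it is positive, Lemma \ref{lemma:AC} and \eqref{deficit} give $\calH u\le c_0R^{5/4}u$. The curvature and the drift $\nabla\log R$ are bounded, so the maximum principle on complete manifolds applies.
\end{proof}

\begin{prop}\label{prop:comparison}
Let $a,b,\ell\ge0$ with $a+b>0$, and put $E=a+bF^{-\ell}$.
\begin{enumerate}
\item[(a)] If $|\calM|\le ER$ at $t=0$, then $|\calM|\le(Ca+C_\ell bF^{-\ell})R$ on $[0,T]$.
\item[(b)] If $u$ is a bounded smooth function with $|\Box u|\le ER^2$, and $|u|\le E$ at $t=0$, then $|u|\le Ca+C_\ell bF^{-\ell}$ on $[0,T]$.
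\end{enumerate}
\end{prop}

\begin{proof}
For $B\ge1$, let
$$P=a+b\Big(\frac{F+B}{1+B}\Big)^{-\ell}.$$
Since $F\ge1$, we have $E\le P\le a+(1+B)^\ell bF^{-\ell}$. Lemma \ref{lemma:shorttime} gives $(F+B)^{-1}\le\min\{CR,B^{-1}\}$, so
$$R|P_F|+|P_{FF}|\le\frac{C_\ell R}{F+B}\,P\le C_\ell B^{-3/4}R^{5/4}P .$$
Choose $B$ large, depending on $n$ and $\ell$. By \eqref{barrier}, the function $G=wP$ then satisfies
$$\min\{\calH G,\Box G\}\ge c_0R^{5/4}G .$$
Part (a) follows from Lemma \ref{lemma:comparison}. For (b), we have $|\Box u|\le2R^{5/4}G$, and we apply the maximum principle to $\pm u-(1+2/c_0)G$.
\end{proof}

We now combine these estimates with almost-orthogonality. Since $\Box Q$ is quadratic in $\calM$, it carries the factor $R^2$ that part (b) requires.

\begin{cor}\label{cor:velocity}
If $|h|_*\le a+bf^{-\ell}$, then on $[0,T]$
\begin{gather}
|\calM|/R+|Q-1|\le Ca+C_\ell bF^{-\ell},\label{velocityest}\\
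|R_{\max}(t)-1|\le Ca+C_\ell b(1+t)^{-\ell}.\label{Rmaxest}
\end{gather}
\end{cor}

\begin{proof}
The bound on $\calM$ follows from \eqref{initial} and Proposition \ref{prop:comparison}(a). Since $|\calM|\le R$, Lemma \ref{lemma:evolution} then gives
$$|\Box Q|=2|\calM|^2\le(Ca+C_\ell bF^{-\ell})R^2 .$$
Part (b) applies to $Q-1$, proving \eqref{velocityest}. By \eqref{MQ} we have $R\le Q+2\tr\calM$, with equality at $x_t$. Also $F\ge m(t)\ge1+t/2$ by \eqref{RandF}. This gives \eqref{Rmaxest}.
\end{proof}

\subsection{Liouville theorem}\label{ss:liouville}

\begin{lemma}\label{lemma:liouville}
Let $N$ solve $\p_tN=\Delta_LN$ on a shrinking round cylinder for $t\le0$, with $|N|\le CR$. Then $N=\lambda\,\Ric$ for a constant $\lambda$.
\end{lemma}

\begin{proof}
The tensor $\Ric$ is parallel and independent of time. The line bundle it spans and the orthogonal complement of that bundle are preserved by $\p_t$ and $\Delta_L$. Write $N=\lambda\Ric+N^\perp$ accordingly, where $\lambda$ is a bounded function.

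On the complement we have $\Ro\le0$, so $\Box|N^\perp|^2\le0$. Since $\sup|N^\perp|\to0$ as $t\to-\infty$, the maximum principle gives $N^\perp=0$. The equation becomes $\Box\lambda=0$. For any $t_0<0$,
$$\Box\big(2(t-t_0)|\nabla\lambda|^2+\lambda^2\big)\le0\qquad(t\ge t_0).$$
Hence $|\nabla\lambda|^2\le C/(t-t_0)$. Letting $t_0\to-\infty$ shows that $\lambda$ is constant.
\end{proof}

\section{Stability}\label{sec:stability}

\subsection{Long-time existence}

\begin{prop}\label{prop:improve}
For each $\delta\in(0,\delta_0]$ there exists $\eps(\delta)>0$, independent of $T$, as follows. If $\|h\|_0\le\eps(\delta)$ and the flow is $\delta_0$-controlled on $[0,T]$, then it is $\delta$-controlled on $[0,T]$.
\end{prop}

\begin{proof}
Corollary \ref{cor:velocity} gives
\begin{equation}\label{smallvelocity}
|\calM|/R+|Q-1|\le C\|h\|_0 ,
\end{equation}
so only the condition on the metric remains. Suppose that it fails. Then there are flows $g_i$ that are $\delta_0$-controlled on $[0,t_i]$, with $\|h_i\|_0\to0$, and points $y_i$ at which $g_i(t_i)$ is not $\delta$-modelled on $\bar g$. Let $R_i=R_{g_i}(y_i,t_i)$. After passing to a subsequence, one of two cases occurs.

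\medskip
\noindent\textbf{Case 1:} $R_i$ is bounded away from zero.

By \eqref{jets} and Lemma \ref{lemma:structure}(a), a subsequence of $(\R^n,g_i(t_i),y_i)$ converges in $C^5$ to a complete manifold. The functions $F_i(\cdot,t_i)-F_i(y_i,t_i)$ converge in $C^2$ to a function $F$. The limit has $R>0$ by \eqref{RandF}, and satisfies \eqref{jets} with $\delta_0$. By \eqref{smallvelocity}, it also satisfies
$$\Ric=\nabla^2F,\qquad R+|\nabla F|^2=1 .$$
It is smooth by elliptic regularity, and Lemma \ref{lemma:rigidity} identifies it with $(\R^n,\bar g)$. So $g_i(t_i)$ is $\delta$-modelled at $y_i$ for large $i$, a contradiction.

\medskip
\noindent\textbf{Case 2:} $R_i\to0$.

By Lemma \ref{lemma:neck}, a subsequence of $(\R^n,R_ig_i(t_i),y_i)$ converges in $C^4$ to the round cylinder of scalar curvature one. Choose $\bar x_i$ with $\bar R(\bar x_i)=R_i$. Then $(\R^n,R_i\bar g,\bar x_i)$ has the same limit, which is again a contradiction.
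\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Choose $\eps_0\le\eps(\delta_0/2)$ so small that the conditions of Definition \ref{defn:controlled} hold with $\delta_0/2$ at $t=0$. This is possible by \eqref{initial}, taking $\Phi$ to be the identity.

Fix $T<T_{\max}$. By Lemma \ref{lemma:shorttime}, $fR$ lies between positive constants on $[0,T]$, and $|\calM|/R$ and $Q$ are Lipschitz in time, uniformly in space. The same lemma bounds the derivatives of $\p_tg=-2\Ric$ at the curvature scale. So, for a fixed embedding $\Phi$, the quantities in Definition \ref{defn:model} are also uniformly Lipschitz in time. Hence there is $\sigma>0$ such that a flow which is $\delta_0/2$-controlled on $[0,t]$ is $\delta_0$-controlled on $[0,\min\{t+\sigma,T\}]$. By Proposition \ref{prop:improve} it is then $\delta_0/2$-controlled on the longer interval. After finitely many steps we reach $T$.

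Thus $|\Rm|\le C$ on $[0,T_{\max})$, and so $T_{\max}=\infty$. The other claims follow from Proposition \ref{prop:improve} and from \eqref{Rmaxest} with $a=\eps$ and $b=0$.
\end{proof}

\subsection{Convergence}

Without decay of $h$, Corollary \ref{cor:velocity} does not show that $\calM$ tends to zero. We show instead that near the tip it approaches a multiple of $\Ric$, which can be absorbed by rescaling $F$.

\begin{prop}\label{prop:kernel}
Let $\|h\|_0\le\eps_0$ and $t_i\to\infty$. After passing to a subsequence, there is a constant $\lambda$, with $|\lambda|\le C\eps_0$, such that for every $\rho>0$
$$\sup_{B_{g(t_i)}(x_{t_i},\rho)}|\calM-\lambda\Ric|(\cdot,t_i)\longrightarrow0 .$$
\end{prop}

\begin{proof}
Put $\tau_i=\sqrt{t_i}$, $s_i=t_i-\tau_i$, and $\mu_i=m(t_i)$. By \eqref{RandF}, we have $\tau_i/2\le\mu_i-m(s_i)\le2\tau_i$. Choose $y_i$ with $F(y_i,s_i)=\mu_i$. Then $R(y_i,s_i)$ is comparable to $\tau_i^{-1}$, and $s_i/\tau_i\to\infty$.

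By Lemma \ref{lemma:neck}(a), the flows rescaled at $(y_i,s_i)$ subconverge to a shrinking cylinder. The linear equation for $\calM$ and the bound $|\calM|\le C\eps_0R$ are scale-invariant. So $\calM$ subconverges smoothly to an ancient solution on the cylinder, which equals $\lambda\Ric$ by Lemma \ref{lemma:liouville}. Here $|\lambda|\le C\eps_0$. The tensor $N=\calM-\lambda\Ric$ solves $\p_tN=\Delta_LN$ along the original flow, and $|N|\le R$ if $\eps_0$ is small.

Fix $A\ge1$ and consider the set
$$U_i=\{|F(\cdot,s_i)-\mu_i|\le A\sqrt{\tau_i}\}.$$
For large $i$ we have $|\nabla F|\ge\frac12$ on $U_i$, so each of its points is within distance $2A\sqrt{\tau_i}$ of the level set through $y_i$. That level set has diameter at most $C\sqrt{\tau_i}$, by Lemma \ref{lemma:neck}(a). Thus $U_i$ stays within bounded rescaled distance of $y_i$, and
\begin{equation}\label{smallonneck}
\sup_{U_i}\,(|N|/R)(\cdot,s_i)\to0 .
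\end{equation}

To carry this estimate forward to the tip, let
$$P=\Big(1+\frac{(F-\mu_i)^2}{\tau_i}\Big)^{1/2}+2C_0\,\frac{t-s_i}{\tau_i},\qquad s_i\le t\le t_i .$$
Then $P\ge1$, $|P_F|\le\tau_i^{-1/2}$, and $|P_{FF}|\le\tau_i^{-1}$. By considering separately the cases $R\le\tau_i^{-1/2}$ and $R\ge\tau_i^{-1/2}$, we see that
$$R\,\tau_i^{-1/2}\le\tau_i^{-1}+\tau_i^{-3/8}R^{5/4}.$$
So \eqref{barrier} gives $\calH(wP)\ge c_0R^{5/4}wP$ for large $i$.

At time $s_i$ we have $|N|/R\le wP/A$ for large $i$. This follows from \eqref{smallonneck} on $U_i$, and from $P\ge A$ elsewhere. By Lemma \ref{lemma:comparison}, the inequality persists up to time $t_i$. On $B_{g(t_i)}(x_{t_i},\rho)$ we have $|F(\cdot,t_i)-\mu_i|\le2\rho$, so $P\le2+2C_0$ there for large $i$. Therefore
$$\limsup_{i\to\infty}\ \sup_{B_{g(t_i)}(x_{t_i},\rho)}|N|(\cdot,t_i)\le C/A .$$
Since $A$ was arbitrary, the proof is complete.
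\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2) and (3)]
Let $t_i\to\infty$. By \eqref{jets} and Shi's estimates, a subsequence of $(\R^n,g(t_i),x_{t_i})$ converges smoothly to a complete limit $(X,g_\infty,x_\infty)$. The functions $F-m$ converge to a function $F_\infty$ with a critical point at $x_\infty$. Proposition \ref{prop:kernel} gives
$$\nabla^2F_\infty=(1-\lambda)\Ric(g_\infty).$$
So the limit is a steady gradient soliton with potential $F_\infty/(1-\lambda)$. Its Hamilton constant is $q=R(x_\infty)=1+O(\eps_0)$. It has $R>0$ and satisfies \eqref{jets}, so Lemma \ref{lemma:rigidity} shows that $(X,qg_\infty,x_\infty)$ is $(\R^n,\bar g,o)$.

By Lemma \ref{lemma:structure}(c), the maximum of $R(\cdot,t_i)$ is attained within bounded distance of $x_{t_i}$. Hence $R_{\max}(t_i)\to q$. Since the sequence $t_i$ was arbitrary, this proves (2).

If $|h|_*\to0$ at infinity, then for each $a>0$ there is $b$ with $|h|_*\le a+bf^{-1}$. By \eqref{Rmaxest}, we have $\limsup_{t\to\infty}|R_{\max}(t)-1|\le Ca$, and so $R_{\max}(t)\to1$. The rate in (3) is \eqref{Rmaxest} with $a=0$ and $b=\|h\|_\ell$.
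\end{proof}

\section{Sharpness}\label{sec:sharp}

\subsection{Oscillation of the scale}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
For small $\theta>0$, let
$$\varphi(\rho)=1+\theta\sin\log\log(\rho+2),\qquad g(0)=\varphi(f)^{-1}\bar g .$$
For $j\ge1$ and $\rho\ge1$ we have $|\varphi^{(j)}(\rho)|\le C_j\theta\rho^{-j}/\log(\rho+2)$. Hence $\|g(0)-\bar g\|_0\le C\theta$, and Theorem \ref{thm:main} applies. The tensors $\Ric$ and $\nabla^2f$ are unchanged by constant rescalings of the metric. The bounds on the derivatives of $\varphi$ therefore show that, at $t=0$,
$$|\calM|/R\to0\quad\text{and}\quad Q-\varphi(f)\to0\qquad\text{at infinity}.$$

Let $u=Q-\varphi(F)$, so that $\Box u=-2|\calM|^2+\varphi''(F)|\nabla F|^2$. Recall that $F^{-2}\le CR^2$. By Proposition \ref{prop:comparison}(a), for each $a>0$ there is $b$ such that
$$|\calM|/R+|\Box u|/R^2\le a+bF^{-1}$$
for all time, and $|u|\le a+bF^{-1}$ at $t=0$. Since $F\ge1+t/2$, Proposition \ref{prop:comparison}(b) shows that $u$ and $|\calM|$ tend to zero uniformly as $t\to\infty$. Evaluating \eqref{MQ} at $x_t$ and using Theorem \ref{thm:main}(2), we find
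$$R_{\max}(t)=\varphi(m(t))+o(1).$$
The function $m$ is continuous and tends to infinity. So every number in $[1-\theta,1+\theta]$ is a limit point of $R_{\max}(t)$.
\end{proof}

\subsection{Finite-time singularities}

We use the following form of Perelman's pseudolocality theorem \cite[Theorem 10.3]{Per02}, \cite{Lu10}. Given $v>0$, there is $\sigma>0$ as follows. Suppose that a complete, bounded-curvature Ricci flow has $|\Rm|\le\rho^{-2}$ at time zero on a ball $B(x,\rho)$ of volume at least $v\rho^n$. Then $|\Rm|\le(\sigma\rho)^{-2}$ on $B_{g(t)}(x,\sigma\rho)$ at all times $t\le(\sigma\rho)^2$ at which the flow is defined.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
Fix $\theta=\min\{\eps,1\}/2n$ and $\max\{\alpha,\frac12\}<\beta<1$. Let $\zeta$ be a cutoff function with values in $[0,1]$, supported in $[-2,2]$ and equal to one on $[-1,1]$. For large $r$, put
$$h=-\theta\,\zeta\big(r^{-\beta}(f-r)\big)\,\bar\psi^2g_{S^{n-1}} .$$
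Then $|h|\le\eps/2$. We have $\bar\psi^2g_{S^{n-1}}=\bar g-ds^2$ and $ds=df/|\bar\nabla f|$, so \eqref{bryantbounds} gives $|\bar\nabla^jh|\le C_jr^{-\beta-(j-1)/2}$ for $j\ge1$. Thus $h$ satisfies the required bound when $r$ is large.

Suppose that, for a sequence $r\to\infty$, the flow exists with bounded curvature up to time $t_r=(1-\frac34\theta)r$. Define $F$ as before. Since $h$ has no radial component, $|\nabla F|\le1$ at $t=0$, and hence at all times.

\medskip
\noindent\emph{Claim.} For large $r$, the function $F(\cdot,t_r)$ takes the value $r$.

\smallskip
Choose $y_r$ with $f(y_r)=(1-\frac12\theta)r$. The distance from $y_r$ to the support of $h$ is comparable to $r$. By \eqref{asymptotics}, $(\R^n,r^{-1}g(0),y_r)$ converges smoothly to the round cylinder with extinction time $1-\frac12\theta$. The corresponding shrinking cylinder has uniformly bounded geometry on $[0,1-\frac34\theta]$.

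If the flows $r^{-1}g(rt)$ converge to this cylinder at some time in that interval, then pseudolocality bounds their curvature at bounded distance for a definite further time. The bound does not depend on the distance. Any limit on the longer interval is therefore complete with bounded curvature, and is the shrinking cylinder by \cite{CZ06}. After finitely many steps we obtain
$$|\Rm|\le C_\theta/r\qquad\text{on }B_{g(0)}(y_r,\sqrt r)\times[0,t_r].$$
Interior estimates and $|\nabla F|\le1$ now give $|\p_tF(y_r,t)|\le C_\theta t^{-1/2}$. Hence
$$F(y_r,t_r)\le(1-\tfrac12\theta)r+C_\theta\sqrt r<r .$$
Since $F(\cdot,t_r)$ tends to infinity at infinity, the claim follows.

\medskip
By uniqueness, the flow is rotationally symmetric. Let $\psi(x,t)$ be the radius of the orbit through $x$. The function $\psi^2$ is smooth, and the Ricci flow equation for a warped product gives
$$\Box\psi^2=-2(n-2)-4|\nabla\psi|^2\le-2(n-2).$$
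We show that, with $a_r=Cr^{1-2\beta}$,
\begin{equation}\label{pinch}
\frac{\psi^2}{2(n-2)}\le\big(1-\tfrac78\theta\big)r-t+a_r\big((F-r)^2+2t\big)\qquad\text{on }[0,t_r].
\end{equation}
At $t=0$, the left side equals $(1-\theta+o(1))r$ where $|f-r|\le r^\beta$. Elsewhere it is at most $Cf\le a_r(f-r)^2$. Applying $\Box$ to the right side gives $-1+2a_r(1-|\nabla F|^2)\ge-1$. The left side grows at most linearly in $f$, so the maximum principle proves \eqref{pinch}.

Evaluate \eqref{pinch} at time $t_r$, at a point where $F=r$. This gives $0\le-\frac18\theta r+2a_rr$, which is false for large $r$ because $a_r\to0$. Hence, for all large $r$, the flow becomes singular by time $t_r$.
\end{proof}

\end{document}
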